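# The sharp regularity threshold for polarized radiative transfer in a rough refractive medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bosboom, Schlottbom and Schwenninger proved that the polarized radiative transfer equation is well posed when the wave speed $\nu$ is $C^{1,1}$. We prove well-posedness, positivity and dissipation for $\nu\in H^s_{\rm loc}$ with $s>3/2$, and so for $\nu\in C^{1,\alpha}$ with $\alpha>1/2$. For every $\alpha<1/2$ we construct a $C^{1,\alpha}$ speed for which uniqueness fails. More generally, the critical exponent in the scale $W^{s,q}$ is $1+\max(1/q,1/2)$. The proof also lowers the Champagnat–Jabin exponent for Newton's equation from $3/4$ to any number above $1/2$, and $1/2$ cannot be lowered.

## 1. Introduction

### 1.1 The equation

Let $\Omega\subseteq\mathbb R^3$ be open with $C^1$ boundary and outer normal $\mathbf n$. The case $\Omega=\mathbb R^3$ is allowed. Put $\mathbb K=\mathbb R^3\setminus\{0\}$, $\mathbb D=\mathbb R^3\times\mathbb K$ and $D=\Omega\times\mathbb K$. Split $\partial\Omega\times\mathbb K$ into $\Gamma_-,\Gamma_0,\Gamma_+$ according to the sign of $k\cdot\mathbf n$. With $\hat k=k/|k|$, let
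$$H=\nu(x)|k|,\qquad b=(\nu\hat k,\,-|k|\nabla\nu),\qquad B=b\cdot\nabla_{x,k},\qquad d\xi=\nu|\hat k\cdot\mathbf n|\,dS\,dk .$$
The unknown $W(t,x,k)$ is a Hermitian $2\times2$ matrix satisfying
$$\partial_tW+BW=\mathcal R(W):=n(JW-WJ)-\Sigma W+SW+F,\qquad W(0)=W_0,\qquad W|_{\Gamma_-}=G. \tag{1}$$
Here $n(x,k)$ is real, $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, and
$$SW(x,k)=\int_{|k'|=|k|}\sigma(x,k\cdot k')\,\mathsf T(k,k')W(x,k')\mathsf T(k,k')^*\,dS(k').$$
As in [BSS], we assume throughout that $\sigma\ge0$, $\mathsf T(k,k')^*=\mathsf T(k',k)$, and
$$\int_{|k'|=|k|}\sigma\,\mathsf T\mathsf T^*\,dS(k')=\Sigma I_2,\qquad \Sigma\in L^\infty. \tag{2}$$
We also assume that $\nu$ is continuous on $\mathbb R^3$ with $0<\nu_{\min}\le\nu\le\nu_{\max}$. Norms are given by $\|W\|_p^p=\int\operatorname{Tr}|W|^p$, and $q'=q/(q-1)$.

### 1.2 Previous results

Bosboom, Schlottbom and Schwenninger [BSS, Theorems 4.8 and 6.1, Section 7] proved existence, uniqueness, positivity and dissipation for (1) when $\nu\in C^{1,1}$ and $n\in L^\infty$. I know of no result for (1) with a rougher graded speed.

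For the scalar equation $\partial_tu+Bu=0$, the theory of DiPerna–Lions [DL] and Ambrosio [A] covers $\nabla\nu\in W^{1,1}_{\rm loc}$ and $\nabla\nu\in BV_{\rm loc}$; see also Bouchut [B]. This still requires two derivatives of $\nu$.

For Newton's equation $\ddot x=f(x)$, in which $f$ plays the role of $\nabla\nu$, Champagnat and Jabin [CJ] obtained a unique volume-preserving flow for $f\in H^{3/4}\cap L^\infty$. They left open the optimality of $3/4$, and they did not prove uniqueness for signed weak solutions. Li [L, §1.5] recently listed the range below $3/4$ as open. Colombo, Hess-Childs and Rowan [CHR] found an almost sure uniqueness threshold $1/2$ for *random* first-order Hölder fields with a multiscale independence structure.

### 1.3 New results

A *ray flow* is a Borel map $z\mapsto\Phi_\cdot(z)\in C(\mathbb R;\mathbb D)$ such that $\Phi_t(z)=z+\int_0^tb(\Phi_s(z))\,ds$ for a.e. $z$ and all $t$, and every $\Phi_t$ preserves Lebesgue measure. A *visit* of a ray is a component $(t_-,t_+)$ of $\{t\in(0,T):\Phi_tz\in D\}$.

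A *mild solution* of (1) is a function $W\in C([0,T];L^p(D))$ with the following property for a.e. $z$. On each visit, $W(t,\Phi_tz)$ agrees a.e. with an absolutely continuous function whose derivative is $\mathcal R(W)(t,\Phi_tz)$. Its initial value is $W_0(z)$ if $t_-=0$, and $G(t_-,\Phi_{t_-}z)$ otherwise.

Let $\mathcal O=(-\infty,T)\times(\mathbb D\setminus(\Gamma_+\cup\Gamma_0))$. A *weak solution* is a function $W\in L^\infty(0,T;L^p(D))$ such that, for all $\varphi\in C^1_c(\mathcal O)$,
$$\int_0^T\!\!\int_D\big[W(\partial_t+B)\varphi+\mathcal R(W)\varphi\big]+\int_DW_0\,\varphi(0)+\int_0^T\!\!\int_{\Gamma_-}G\varphi\,d\xi\,dt=0. \tag{3}$$

**Theorem 1 (well-posedness).** Let $1<q\le2$, $s>1+1/q$, $\nu\in W^{s,q}_{\rm loc}(\mathbb R^3)$ and $n\in L^q_{\rm loc}(\mathbb D)$. Let $1\le p<\infty$, $W_0\in L^p(D)$, $F\in L^1(0,T;L^p(D))$ and $G\in L^p((0,T)\times\Gamma_-,dt\,d\xi)$.

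(a) There is a ray flow, unique up to null sets, and it is a group.

(b) Problem (1) has a unique mild solution. It is positive semidefinite if $W_0,F,G$ are. It has an outflow trace $W_+$, and
$$\|W(t)\|_p^p+\int_0^t\|W_+\|^p_{L^p(d\xi)}\le\|W_0\|_p^p+\int_0^t\|G\|^p_{L^p(d\xi)}+p\int_0^t\|F\|_p\|W\|_p^{p-1}. \tag{4}$$

(c) If $p\ge q'$, the mild solution is the only weak solution. For $F=G=0$ it defines a contraction $C_0$-semigroup. The domain of the generator consists of all $W_0\in L^p$ for which $BW_0-n(JW_0-W_0J)\in L^p$, with zero inflow, in the weak sense. Such data give classical solutions when $G=0$ and $F\in C^1([0,T];L^p)$.

For $q>2$ we have $W^{s,q}_{\rm loc}\subset H^{s'}_{\rm loc}$ whenever $s'<s$. So Theorem 1 gives well-posedness for $\nu\in W^{s,q}_{\rm loc}$, $1<q\le\infty$, as soon as
$$s>s_*(q):=1+\max(1/q,\,1/2).$$
Here $W^{1+\alpha,\infty}$ means $C^{1,\alpha}$.

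**Theorem 2 (sharpness).** Let $1\le q\le\infty$ and $1<s<s_*(q)$. There is a continuous $\nu\in W^{s,q}_{\rm loc}(\mathbb R^3)$, uniformly as close to $1$ as desired, with the following property. For $\Omega=\mathbb R^3$ and $n=\sigma=F=0$, problem (1) has two different bounded, compactly supported, positive semidefinite weak solutions with the same initial value.

The endpoint $s=s_*(q)$, $q>1$, is not settled here. Our inflow data lie in the flux space and need no time regularity or compatibility condition. In [BSS] they are $C^1$ in time with values in a larger, weighted space.

Theorem 1 rests on a result for general second-order equations
$$\ddot\gamma=f(\gamma)Q(\dot\gamma)\quad\text{in }\mathbb R^d, \tag{5}$$
where $f$ is matrix valued and $Q$ is smooth and vector valued. Put
$$\mathcal L=\partial_t+v\cdot\nabla_x+fQ\cdot\nabla_v,\qquad \mathcal L'\psi=\mathcal L\psi+\psi\operatorname{div}_v(fQ).$$
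The equation $\mathcal LU=g$ means that $\int(U\mathcal L'\psi+g\psi)=0$ for all test functions $\psi$.

**Theorem 3 (chain rule).** Let $1<q\le2$, $r>1/q$ and $f\in W^{r,q}_{\rm loc}$. Let $\mu$ be a Borel measure on $C^1(\mathbb R;\mathbb R^d)$, concentrated on solutions of (5). Suppose that for every $t$ the distribution of $(\gamma_t,\dot\gamma_t)$ is at most $C_0\,dx\,dv$.

Let $O\subset\mathbb R^{1+2d}$ be open, $U\in L^{q'}_{\rm loc}(O)$ and $\mathcal LU=g\in L^1_{\rm loc}(O)$. Then for $\mu$-a.e. $\gamma$,
$$\frac d{dt}U(t,\gamma_t,\dot\gamma_t)=g(t,\gamma_t,\dot\gamma_t)$$
in distributions on $\{t:(t,\gamma_t,\dot\gamma_t)\in O\}$.

**Corollary 4.** Let $f\in W^{r,q}_{\rm loc}\cap L^\infty(\mathbb R^d;\mathbb R^d)$ with $1<q\le2$ and $r>1/q$, for example $f\in H^r\cap L^\infty$ with $r>1/2$. Then $\ddot x=f(x)$ has a unique volume-preserving flow. Weak solutions of $\partial_tu+v\cdot\nabla_xu+f\cdot\nabla_vu=0$ in $L^{q'}_{\rm loc}([0,T)\times\mathbb R^{2d})$ are determined by their initial values.

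**Method.** We show that integration along the rough trajectories gains almost half a derivative in $L^2$, outside a small set of trajectories. We use the commutator multiplier of Jabin, Lin and Tadmor [JLT] (see also [AL]), applied to pairs of trajectories with a corrected relative velocity. The correction is a time-averaged field of the kind used by Catellier and Gubinelli [CG]. The estimate bounds the same averaged field that makes up the correction, so it closes on itself. The same correction then gives a commutator argument in the style of [DL].

## 2. Averaging along rough trajectories

In this section $1<q\le2$, $1/q<r<1$, $f\in W^{r,q}(\mathbb R^d)$ and $Q\in C_c^\infty$. The measure $\mu$ is as in Theorem 3, and $|\gamma_t|,|\dot\gamma_t|\le R$ on $[0,T]$ for $\mu$-a.e. $\gamma$. In particular $\mu$ is finite. Constants may depend on all these data. Define
$$I_tg(\gamma,y)=\int_0^tg(\gamma_s+y)Q(\dot\gamma_s)\,ds,\qquad I^*g=\sup_{0\le t\le T}|I_tg|.$$
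The bound on the marginals gives, for $1\le p\le 2$,
$$\|I^*g(\cdot,y)\|_{L^p(\mu)}\le C\|g\|_p. \tag{6}$$

Let $1=\sum_{j\ge0}P_j$ be a radial Littlewood–Paley decomposition, with $P_j$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. Write $f_j=P_jf$, so that $\|f_j\|_q\le C2^{-jr}$. Set
$$m_j(\gamma)=\sup_{|y|\le2^{-j}}\big(I^*f_j+2^{-j}I^*\nabla f_j\big)(\gamma,y),\qquad f^*(x)=\sum_j\sup_{|y|\le2^{-j}}|f_j(x+y)|,$$
$$L_j(\gamma)=\int_0^Tf^*(\gamma_t)\,dt+\sum_{i\ge0}2^{\min(i,j)}m_i(\gamma).$$
The function $f_j$ is reproduced by convolution with a Schwartz function at scale $2^{-j}$. Hence, with $\omega_j(y)=C2^{jd}(1+2^j|y|)^{-d-1}$,
$$m_j(\gamma)\le\int\omega_j(y)\,I^*f_j(\gamma,y)\,dy,\qquad f^*\le\sum_j\omega_j*|f_j|. \tag{7}$$
So $f^*\in L^q$, and by (6) each $L_j$ is finite a.e.

**Lemma 5.** Let $j\ge0$, $\Lambda\ge1$ and $E=\{L_j\le\Lambda\}$. For all $g\in L^q$ and $y\in\mathbb R^d$,
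$$\|I^*P_jg(\cdot,y)\|_{L^q(E)}\le C(j+1)^2(\Lambda2^{-j})^{1/q'}\|g\|_q .$$

*Proof.* Translating $g$, we may take $y=0$. Put $h=2^{-j}$ and $\varepsilon=\Lambda h$. By (6) we may assume $\varepsilon<1$, so $j\ge1$.

Take a real $\phi\in L^2(E)$ of norm one, extended by zero. Let $u_t(x,v)$ be the density of the image of $\phi\mu$ under $\gamma\mapsto(\gamma_t,\dot\gamma_t)$. Then $\|u_t\|_2\le C$. Put $\rho_t=\int u_tQ\,dv$. We first prove
$$\int_0^T\|P_j\rho_t\|_2^2\,dt\le C(j+1)\varepsilon. \tag{8}$$

*Step 1: an almost positive kernel.* Choose an even $\vartheta\in C_c^\infty(B_1)$ with $\hat\vartheta\ge0$ everywhere and $\hat\vartheta>0$ on $\{|\xi|\le2\}$. The convolution square of an even probability density in $C_c^\infty(B_{1/2})$ will do. Let $\vartheta_h=h^{-d}\vartheta(\cdot/h)$.

Let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. With $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$, define
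$$\hat\Psi(\zeta)=\langle\zeta\rangle^{-1}\chi(\varepsilon\zeta),\qquad \mathcal K(y,w)=h\nabla\vartheta_h(y)\cdot\nabla\Psi(w),\qquad \mathcal M=w\cdot\nabla_y\mathcal K.$$
The Jacobian matrix of $\zeta/\langle\zeta\rangle$ is at least $\langle\zeta\rangle^{-3}I$, and $\langle\zeta\rangle^{-3}(1-\chi(\varepsilon\zeta))\le\varepsilon$. Therefore
$$\hat{\mathcal M}(\xi,\zeta)=h\hat\vartheta(h\xi)\sum_{a,b}\xi_a\xi_b\,\partial_a(\zeta_b\hat\Psi)\ \ge\ h^{-1}|h\xi|^2\hat\vartheta(h\xi)\big(\langle\zeta\rangle^{-3}-C\varepsilon\big).$$
By Plancherel in $v$ and Cauchy–Schwarz, $|\hat\rho_t(\xi)|^2\le C\int|\hat u_t(\xi,\zeta)|^2\langle\zeta\rangle^{-3}d\zeta$.

For two curves $\gamma,\gamma'$, write $y=\gamma'_t-\gamma_t$ and $w=\dot y$. Since $\varepsilon/h=\Lambda$, Plancherel gives
$$\iint\phi(\gamma)\phi(\gamma')\mathcal M(y,w)\,d\mu\,d\mu\ \ge\ ch^{-1}\|P_j\rho_t\|_2^2-C\Lambda. \tag{9}$$

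For $l=1,2$, the dyadic piece of $\hat\Psi$ at $\langle\zeta\rangle\sim2^i\lesssim1/\varepsilon$ contributes at most $C2^{i(d+l-1)}(1+2^i|w|)^{-d-2}$ to $|\nabla^l\Psi(w)|$. Summing gives $|\nabla^l\Psi(w)|\le C(|w|+\varepsilon)^{1-d-l}$. Thus, with $\kappa(y,w)=h^{-d}\mathbf 1_{|y|\le h}(|w|+\varepsilon)^{-d}$,
$$|\mathcal K|+(|w|+\varepsilon)\big(|\nabla_w\mathcal K|+h|\nabla_w\nabla_y\mathcal K|\big)\le C\kappa. \tag{10}$$
Since $|w|\le2R$ and $\varepsilon\ge h$, for each fixed $t$ and $\gamma$ we have
$$\int\kappa(y,w)\,d\mu(\gamma')\le C(j+1). \tag{11}$$
The same holds with $\gamma$ and $\gamma'$ exchanged.

*Step 2: the corrected velocity.* Let $f^{\rm lo}=\sum_{i\le j}f_i$ and $f^{\rm hi}=f-f^{\rm lo}$. For $\gamma,\gamma'\in E$, put $\tilde w=w-a$, where
$$a(t)=I_tf^{\rm lo}(\gamma,y(t))-I_tf^{\rm lo}(\gamma,0)+I_tf^{\rm hi}(\gamma',0)-I_tf^{\rm hi}(\gamma,0).$$
Equation (5) gives the exact identity
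$$\dot{\tilde w}=f^{\rm lo}(\gamma'_t)\big[Q(\dot\gamma'_t)-Q(\dot\gamma_t)\big]-(w\cdot\nabla_y)I_tf^{\rm lo}(\gamma,y).$$
At every time with $|y|\le h$, the definition of $L_j$ yields
$$|a|\le hL_j(\gamma)+hL_j(\gamma')\le2\varepsilon,\qquad |\dot{\tilde w}|\le C(\Lambda+\beta)|w|,$$
where $\beta=\min(f^*(\gamma_t),f^*(\gamma'_t))$. At all other times $\mathcal K(y,\cdot)$ and its derivatives vanish. Now
$$\mathcal M(y,w)-\frac d{dt}\mathcal K(y,\tilde w)=w\cdot\big[\nabla_y\mathcal K(y,w)-\nabla_y\mathcal K(y,\tilde w)\big]-\dot{\tilde w}\cdot\nabla_w\mathcal K(y,\tilde w).$$
On the segment from $w$ to $\tilde w$, the quantity $|\cdot|+\varepsilon$ is comparable to $|w|+\varepsilon$. So by (10) the right side is at most $C(\Lambda+\beta)\kappa(y,w)$ in modulus. Hence
$$\Big|\int_0^T\mathcal M(y,w)\,dt\Big|\le C\kappa|_{t=0}+C\kappa|_{t=T}+C\int_0^T(\Lambda+\beta)\kappa\,dt.$$
Multiply by $|\phi(\gamma)\phi(\gamma')|\le\frac12(\phi(\gamma)^2+\phi(\gamma')^2)$ and integrate. By symmetry and (11), the result is at most
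$$C(j+1)\int\phi(\gamma)^2\Big(\Lambda+\int_0^Tf^*(\gamma_t)\,dt\Big)d\mu\le C(j+1)\Lambda.$$
Together with (9), this proves (8).

*Step 3: duality and the supremum in time.* We have $\int\phi\,(I_{t_2}-I_{t_1})P_jg\,d\mu=\int_{t_1}^{t_2}\!\int g\,P_j\rho_t\,dx\,dt$. So (8) gives
$$\|(I_{t_2}-I_{t_1})P_jg\|_{L^2(E)}^2\le C(j+1)\varepsilon\,|t_2-t_1|\,\|g\|_2^2.$$
Every interval $[0,t]$ is a union of at most one dyadic subinterval of $[0,T]$ from each generation $0,\dots,j$, and a remainder contained in an interval of generation $j$.

In each generation, bound the maximum over intervals by the $\ell^2$ sum. This contributes $C((j+1)\varepsilon)^{1/2}\|g\|_2$ per generation. By Cauchy–Schwarz in time, the remainder contributes $Ch^{1/2}\|g\|_2$. Thus
$$\|I^*P_jg\|_{L^2(E)}\le C(j+1)^{3/2}\varepsilon^{1/2}\|g\|_2.$$
Marcinkiewicz interpolation with the case $p=1$ of (6) finishes the proof. ∎

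**Proposition 6.** For $\Lambda\ge1$ there are Borel sets $E_\Lambda$ with $\mu(E_\Lambda^c)\le C/\Lambda$ such that, for every smooth $g\in W^{1,q}$,
$$\sup_y\|I^*\nabla g(\cdot,y)\|_{L^q(E_\Lambda)}\le C\Lambda^{1/q'}\|g\|_{W^{r,q}}. \tag{12}$$

*Proof.* On $\{L_j\le\Lambda\}$ we have $L_i\le2^{i-\min(i,j)}\Lambda$ for every $i$. Apply Lemma 5 at level $i$ to $(P_{i-1}+P_i+P_{i+1})f$, with $P_{-1}=0$, and use (7). This gives
$$\|m_i\|_{L^q(\{L_j\le\Lambda\})}\le C(i+1)^2\big(\Lambda2^{-\min(i,j)}\big)^{1/q'}2^{-ir}.$$
Since $r>1/q$, we obtain, uniformly in $j$,
$$\|L_j\|_{L^q(\{L_j\le\Lambda\})}\le C+C\Lambda^{1/q'}\sum_i(i+1)^22^{i(1/q-r)}\le C\Lambda^{1/q'}.$$
Chebyshev's inequality gives $\mu(\Lambda/2<L_j\le\Lambda)\le C\Lambda^{q/q'-q}=C/\Lambda$. As $L_j$ is finite a.e., a dyadic sum gives $\mu(L_j>\Lambda)\le C/\Lambda$.

The $L_j$ increase with $j$, so $E_\Lambda=\{\sup_jL_j\le\Lambda\}$ satisfies $\mu(E_\Lambda^c)\le C/\Lambda$. On this set Lemma 5 gives
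$$\|I^*P_j\nabla g(\cdot,y)\|_{L^q(E_\Lambda)}\le C\Lambda^{1/q'}(j+1)^22^{j(1/q-r)}\|g\|_{W^{r,q}}.$$
Summing over $j$ proves (12). ∎

## 3. Proof of Theorem 3

We may assume $r<1$. Multiplying $U$ by countably many cutoffs and shifting time, we may assume that $U\in L^{q'}$ and $g\in L^1$ have compact support in $(0,T)\times\mathbb R^{2d}$. Restrict $\mu$ to curves with $|\gamma|,|\dot\gamma|\le R$ on $[0,T]$, and cut off $f$ and $Q$ outside large balls. We are then in the setting of Section 2.

Fix $E=E_\Lambda$ and $\theta\in C_c^\infty(0,T)$. It suffices to show that
$$\Delta(\gamma):=\int_0^T(\theta'U+\theta g)(t,\gamma_t,\dot\gamma_t)\,dt=0\quad\text{for a.e. }\gamma\in E.$$

For $0<\varepsilon<1$, choose a mollification $f^\varepsilon$ of $f$ with $\|f-f^\varepsilon\|_q\le\varepsilon$. It satisfies $\|f^\varepsilon\|_{W^{r,q}}\le\|f\|_{W^{r,q}}$. For each $\gamma$, define
$$A(t,y)=\frac{I_tf^\varepsilon(\gamma,\varepsilon y)-I_tf^\varepsilon(\gamma,0)}{\varepsilon},\qquad A_0(y)=\sup_t|A(t,y)|,\qquad A_1(y)=\sup_t|\nabla_yA(t,y)|.$$
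Then $A_0$ is Lipschitz, $|\nabla A_0|\le A_1$ a.e., and $A_0(y)\le\int_0^1A_1(\tau y)\,d\tau$ for $|y|\le1$. By (12),
$$\|A_0(y)\|_{L^q(E)}+\|A_1(y)\|_{L^q(E)}\le C\qquad(|y|\le1), \tag{13}$$
with $C$ independent of $\varepsilon$.

Introduce moving coordinates $(y,w)$ by
$$x=\gamma_t+\varepsilon y,\qquad v=\dot\gamma_t+\varepsilon\big(w+A(t,y)\big).$$
Let $\varrho\in C_c^\infty(B_1)$ be a probability density. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $M\ge1$, set
$$\psi_\varepsilon(t,x,v)=\varepsilon^{-2d}\varrho(y)\,\chi(A_0(y)/M)\,\varrho(w).$$
Its mass in $(x,v)$ is $c_\varepsilon(\gamma)=\int\varrho\,\chi(A_0/M)\,dy\in[0,1]$, which does not depend on $t$. Hence $\int\mathcal L'\psi_\varepsilon\,dx\,dv=0$ for a.e. $t$. Also, by (13),
$$\int_E(1-c_\varepsilon)\,d\mu\le C/M. \tag{14}$$

Direct computation gives $\mathcal Ly=w+A$ and
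$$\mathcal Lw=f(x)\frac{Q(v)-Q(\dot\gamma_t)}\varepsilon+\frac{(f-f^\varepsilon)(x)-(f-f^\varepsilon)(\gamma_t)}{\varepsilon}\,Q(\dot\gamma_t)-\big((w+A)\cdot\nabla_y\big)A.$$
On the support of $\psi_\varepsilon$ we have $|y|\le1$ and $|w+A|\le3M$. Therefore
$$|\mathcal L'\psi_\varepsilon|\le C_M\,\varepsilon^{-2d}\,\mathbf 1_{\{|x-\gamma_t|\le\varepsilon,\ |v-\dot\gamma_t|\le3M\varepsilon\}}\ \beta(\gamma,t,y),$$
where
$$\beta=1+A_1(y)+|f(x)|+\varepsilon^{-1}|f-f^\varepsilon|(x)+\varepsilon^{-1}|f-f^\varepsilon|(\gamma_t).$$
By (13) and the bound on the marginals, $\beta$ is bounded in $L^q(E\times(0,T)\times B_1)$, uniformly in $\varepsilon$.

For a.e. $\gamma$, the function $\theta\psi_\varepsilon$ has compact support, is Lipschitz in $(x,v)$, and has time derivative in $L^q$. By mollification it is an admissible test function. So
$$\int(\theta'U+\theta g)\psi_\varepsilon=-\int\theta\,\big[U(t,x,v)-U(t,\gamma_t,\dot\gamma_t)\big]\mathcal L'\psi_\varepsilon .$$
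By Hölder's inequality and the bound on the marginals, the $L^1(E)$ norm of the right side is at most
$$C_M\sup_{|z|\le4M\varepsilon}\|U(\cdot,\cdot+z)-U\|_{q'}.$$
This tends to $0$ with $\varepsilon$, because $q'<\infty$.

By continuity of translations in $L^1$, the left side differs from $c_\varepsilon\Delta$ by $o(1)$ in $L^1(E)$. Thus $c_\varepsilon\Delta\to0$ in $L^1(E)$. Since $\min(1,|\Delta|)\le c_\varepsilon|\Delta|+1-c_\varepsilon$, (14) gives $\int_E\min(1,|\Delta|)\,d\mu\le C/M$. Let $M\to\infty$. ∎

## 4. The ray flow

Assume the hypotheses of Theorem 1, with $s<2$ without loss of generality. We use the standard fact that $W^{s,q}_{\rm loc}\cap L^\infty$, for noninteger $s>0$ and $1\le q\le\infty$, is stable under composition with smooth functions [BCD, Theorem 2.87]. Hence $\ell:=\nabla\log\nu\in W^{s-1,q}_{\rm loc}$.

Following [A], call a measure $\eta$ on $C(\mathbb R;\mathbb D)$ a *ray measure* if it is concentrated on integral curves $Z=(X,K)$ of $b$ and every $Z_t$ has Lebesgue distribution.

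**Existence of a ray measure.** Mollify $\nu$. The resulting fields $b_l$ converge to $b$ in $L^q_{\rm loc}$. Their flows preserve volume, and conservation of the Hamiltonian gives
$$|X_t-X_0|\le\nu_{\max}|t|,\qquad \nu_{\min}/\nu_{\max}\le|K_t|/|K_0|\le\nu_{\max}/\nu_{\min}. \tag{15}$$
For each open $V\Subset\mathbb D$, the integrals $\int_V\int_{-T}^T|\dot Z|^q\,dt\,dZ_0$ are therefore bounded in $l$. Since $q>1$, the distributions of the paths starting in $V$ are tight. A diagonal subsequence has a limit $\eta$, and by (15) its marginals are Lebesgue measure.

For any continuous field $\tilde b$, passing to the limit gives
$$\int_{\{Z_0\in V\}}\Big|Z_t-Z_0-\int_0^t\tilde b(Z_\tau)\,d\tau\Big|\,d\eta\le|t|\,\|b-\tilde b\|_{L^1(V')},$$
where $V'\Subset\mathbb D$ depends only on $V$ and $t$. Letting $\tilde b\to b$ shows that $\eta$ is a ray measure.

**Lemma 7.** Let $\eta$ be any ray measure and let $O\subset\mathbb R\times\mathbb D$ be open. Suppose $u\in L^{q'}_{\rm loc}(O)$ and $(\partial_t+B)u=g\in L^1_{\rm loc}(O)$. Then for $\eta$-a.e. $Z$, we have $\frac d{dt}u(t,Z_t)=g(t,Z_t)$ in distributions on $\{t:(t,Z_t)\in O\}$.

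*Proof.* Mollifying $\nu$ and using the marginals shows that, for a.e. $Z$, the function $\nu(X_t)$ is locally absolutely continuous with derivative $\nabla\nu(X_t)\cdot\dot X_t$. Hence $H(Z_t)$ is constant. The curve $\gamma_\tau=X_{H\tau}$ has velocity $\nu^2K$ and solves
$$\ddot\gamma=2(\ell(\gamma)\cdot\dot\gamma)\dot\gamma-|\dot\gamma|^2\ell(\gamma).$$
This has the form (5) with $r=s-1>1/q$, and $\operatorname{div}_v(fQ)=6\,\ell\cdot v$.

If $H_i$ is a countably valued Borel function of $H$, its level sets are invariant, so $Z_{H_i\tau}$ has Lebesgue distribution. Let $H_i\to H$ and apply Fatou's lemma to continuous nonnegative test functions. The distribution of $Z_{H\tau}$ is then at most Lebesgue measure. So that of $(\gamma_\tau,\dot\gamma_\tau)$ is at most $\nu_{\min}^{-6}\,dx\,dv$.

The homeomorphism $\Theta(t,x,k)=(t/H,x,\nu^2k)=(\tau,x,v)$ satisfies $d\tau\,dx\,dv=\nu^6H^{-1}dt\,dx\,dk$. For $\psi\in C_c^\infty(\Theta(O))$, put $\varphi=\nu^6\,\psi\circ\Theta$. Then $\nabla_x\varphi\in L^q$ and $\nabla_{t,k}\varphi\in L^\infty$. Since the $x$-component of $b$ is bounded and its $k$-component is in $L^q_{\rm loc}$, mollification shows that $\varphi$ is an admissible test function for $u$.

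Using $BH=0$, we compute
$$(\partial_t+B)\varphi=\nu^6H^{-1}(\mathcal L'\psi)\circ\Theta.$$
Thus $\mathcal L(u\circ\Theta^{-1})=(Hg)\circ\Theta^{-1}$. Apply Theorem 3 and undo the time change. ∎

**Proof of Theorem 1(a).** Let $\eta$ be a ray measure, $\phi\in C_c(\mathbb D)$ and $t_1\in\mathbb R$. Put $\psi=\phi(Z_{t_1})$, and let $u(t,\cdot)$ be the density of the image of $\psi\eta$ under $Z\mapsto Z_t$. Then $u$ is a bounded solution of $(\partial_t+B)u=0$. Moreover, $u(t,Z_t)$ is the orthogonal projection of $\psi$ in $L^2(\eta)$ onto the functions of $Z_t$.

By Lemma 7, this projection is the same for a.e. $t$. Its distance from $\psi$ is at most $\|\phi(Z_t)-\psi\|_{L^2(\eta)}$, which tends to $0$ as $t\to t_1$. So $\psi$ is a function of $Z_t$ for a.e. $t$. Using countably many $\phi$ and $t_1$, we find a time $t_0$ such that the whole path $Z$ is a.e. a Borel function of $Z_{t_0}$.

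Apply this to the average of two ray measures. Both are carried by the same graph and have the same marginal at $t_0$, so they coincide. The ray measure is therefore unique, and hence invariant under time shifts. So $Z$ is a function of $Z_0$, which defines $\Phi$, and shift invariance gives the group law. Every ray flow induces a ray measure, so $\Phi$ is unique. ∎

**Proof of Corollary 4.** Repeat the construction of $\eta$ and the last proof. Replace (15) by $|\dot\gamma_t-\dot\gamma_0|\le\|f\|_\infty|t|$, and Lemma 7 by Theorem 3. This gives the unique flow. A weak solution with zero initial value, extended by zero to $t<0$, is constant along a.e. trajectory by Theorem 3. Hence it vanishes. ∎

## 5. Proof of Theorem 1(b) and (c)

**Boundary crossings.** The curves $X_t$ are $C^1$. If a ray meets $\Gamma_0$ at a time $t_0\in(-T,T)$, then $\operatorname{dist}(X_t,\partial\Omega)=o(|t-t_0|)$. Hence
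$$\varepsilon^{-1}\big|\{|t|<T:\operatorname{dist}(X_t,\partial\Omega)<\varepsilon\}\big|\to\infty\quad\text{as }\varepsilon\to0.$$
By (15) and volume preservation, the integral of this quantity over a compact set of initial points is bounded in $\varepsilon$. By Fatou's lemma, a.e. ray avoids $\Gamma_0$. It therefore meets the boundary transversally, and finitely often in bounded time.

For Borel $\varphi\ge0$ we have the flux formula
$$\int_{\mathbb D}\ \sum_{t:\,\Phi_tz\in\Gamma_\pm}\varphi(t,\Phi_tz)\,dz=\int_{\mathbb R}\int_{\Gamma_\pm}\varphi\,d\xi\,dt. \tag{16}$$
Indeed, let $\varphi\in C^1_c$ have support disjoint from $\mathbb R\times(\Gamma_\mp\cup\Gamma_0)$. Then both sides equal $\pm\int_{\mathbb R}\int_D(\partial_t+B)\varphi$: the left by integration along rays, and the right by the divergence theorem. Such $\varphi$ determine both measures.

**Scattering.** We need the following inequality of [BSS, Proposition 4.5], for Hermitian $W$ and $V$:
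$$\int_D|\operatorname{Tr}(V\,SW)|\le\|\Sigma^{1/p}W\|_p\,\|\Sigma^{1/p'}V\|_{p'}. \tag{17}$$
Here is a direct proof. Let $(w_a,e_a)$ and $(v_b,e'_b)$ be orthonormal eigensystems of $W(x,k')$ and $V(x,k)$. Then
$$\operatorname{Tr}(V\mathsf TW\mathsf T^*)=\sum_{a,b}w_av_b|\langle e_b',\mathsf Te_a\rangle|^2 .$$
Apply Hölder's inequality for the measure $\sigma|\langle e'_b,\mathsf Te_a\rangle|^2dS(k')\,dk\,dx$. By (2) and the symmetry of $\mathsf T$, its marginals in $(x,k',a)$ and in $(x,k,b)$ both have density $\Sigma$. This proves (17).

In particular $\|S\|_{L^p\to L^p}\le\|\Sigma\|_\infty$. By its definition, $S$ also preserves positivity.

**Mild solutions.** First omit the term $SW$. For a.e. $z$, the coefficients and $F$ are integrable on each visit. The resulting linear ODE has the propagator
$$W\mapsto e^{-\int\Sigma}\,e^{J\int n}\,W\,e^{-J\int n},$$
which preserves positivity and contracts every Schatten norm.

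Let $w(t,z)$ be the solution with the prescribed initial values on the visits, and zero while the ray is outside $\overline\Omega$. By (16) and volume preservation, $\sup_t|w(t,\cdot)|\in L^p(\mathbb D)$. For each fixed $t_0$, a.e. ray is off the boundary at time $t_0$, so $w(\cdot,z)$ is continuous there. Dominated convergence gives $w\in C([0,T];L^p)$.

Composition with $\Phi_{-t}$ is a strongly continuous group of isometries of $L^p(\mathbb D)$. Therefore
$$\mathcal T(W_0,G,F)(t):=w(t,\Phi_{-t}\,\cdot)$$
belongs to $C([0,T];L^p(D))$. The map $\mathcal T$ preserves positivity, and $\|\mathcal T(0,0,F)(t)\|_p\le\int_0^t\|F\|_p$.

Mild solutions of (1) are exactly the solutions of $W=\mathcal T(W_0,G,F+SW)$. Picard iteration starting from $0$ converges to a unique solution and preserves positivity.

**Dissipation.** Now let $w$ be the full solution along a ray, and put $V=\operatorname{sgn}(w)|w|^{p-1}$. Then $pV$ is a subgradient of the convex function $\operatorname{Tr}|\cdot|^p$ at $w$. So $\frac d{dt}\operatorname{Tr}|w|^p=p\operatorname{Tr}(V\dot w)$ a.e. on each visit.

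Integrate this identity over the visits and over $z$. The term containing $J$ vanishes, because $V$ commutes with $w$. The term $SW-\Sigma W$ contributes a nonpositive amount, by (17). Hölder's inequality bounds the source term, and (16) identifies the inflow term.

Define $W_+$ as the density, with respect to $dt\,d\xi$, of the measure $\varphi\mapsto\int\sum_{\rm exits}w\,\varphi\,dz$. By (16) and Jensen's inequality, $\int_0^t\|W_+\|_{L^p(d\xi)}^p$ is at most the total contribution of the exits before time $t$. This proves (4), and so (b).

**Weak solutions.** Let $p\ge q'$, so that $bW$ and $nW$ are locally integrable. Integrate by parts on each visit, integrate in $z$, and use (16). This shows that the mild solution satisfies (3).

Conversely, let $W$ be a weak solution with zero data. Extend $W$ and $\mathcal R(W)$ by zero to $t<0$ and to $x\notin\Omega$. Then (3) says that $(\partial_t+B)W=\mathcal R(W)$ in $\mathcal O$. Apply Lemma 7 to each entry. For a.e. ray and each visit, $W(t,\Phi_tz)$ has a locally absolutely continuous version on a neighbourhood of $[t_-,t_+)$. It vanishes just before $t_-$, so its initial value is zero. Thus $W=\mathcal T(0,0,SW)$, and Gronwall's lemma gives $W=0$.

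Uniqueness and (4) give a contraction semigroup $e^{t\mathcal A}$. We have $\mathcal AW_0=Y$ exactly when
$$W_0=e^{t\mathcal A}W_0-\int_0^te^{\tau\mathcal A}Y\,d\tau\quad\text{for all }t\ge 0.$$
The right side is the weak solution with initial value $W_0$, zero inflow and source $-Y$. By uniqueness, the identity holds exactly when the constant function $W_0$ is a weak solution with these data. Since $S-\Sigma$ is bounded, this identifies the domain. The assertion on classical solutions is then standard [P, §4.2]. ∎

## 6. Proof of Theorem 2

The medium consists of thin layers accumulating at a plane. Each layer amplifies the separation of two rays to the wavelength of the next layer. The use of one scale at a time goes back to examples such as Depauw's [D], and randomized versions for first-order fields appear in [CHR].

### 6.1 The medium

Since $s<s_*(q)$, we can choose $\theta\in(0,1)$ and $0<\delta\le\frac14\min(\theta,1-\theta)$ with
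$$s+\delta-\tfrac32+\theta\big(\tfrac12-\tfrac1q\big)<0. \tag{18}$$
Put
$$\lambda_j=2^j,\quad d_j=\lambda_j^{-\theta},\quad \kappa_j=\lambda_j^{\delta-1},\quad a_j=\kappa_j(2\pi\lambda_jd_j)^{-1/2},\quad z_j=1/j.$$
Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Let $\varphi_j$ be independent and uniform on $[0,2\pi]$, and set
$$U_j(x)=a_j\,\chi\Big(\frac{x_3-z_j}{d_j}\Big)\sin\Big(\lambda_j\Big(x_1-\frac{(x_3-z_j)^2}{2d_j}\Big)+\varphi_j+\frac\pi4\Big).$$
Below, $j_0$ is a large constant, independent of the phases. In particular, the slabs $|x_3-z_j|\le4d_j$ are disjoint for $j\ge j_0$. Define
$$U^l=\sum_{j=j_0}^lU_j,\qquad \nu_l=(1+2U^l)^{-1/2},\qquad \nu=\lim_{l\to\infty}\nu_l.$$

We have $|\nabla^iU_j|\le Ca_j\lambda_j^i$ for $i\le2$. By interpolation, the $W^{s,q}$ norm of $U_j$ on a fixed ball is at most $Ca_j\lambda_j^sd_j^{1/q}$. This is summable by (18). So $\nu$ is continuous, lies in $W^{s,q}_{\rm loc}$, and is close to $1$ for large $j_0$. The fields $b_l$ of $\nu_l$ converge to $b$ in $L^1_{\rm loc}$.

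Let $\Phi^l$ be the smooth ray flow of $\nu_l$. With $\mathbf p=k/H$ and $d\tau=\nu_l^2\,dt$, its rays satisfy
$$x'=\mathbf p,\qquad \mathbf p'=\nabla U^l(x),\qquad |\mathbf p|^2=1+2U^l. \tag{19}$$
The component $p_2$ is constant. Between the layers, rays are straight and $|\mathbf p|=1$.

### 6.2 Crossing one layer

For a line whose projection is $x_1=x_*+mx_3$, define its phase at level $j$ by
$$\alpha_j=\lambda_j\big(x_*+mz_j+m^2d_j/2\big).$$

**Lemma 8.** A ray arriving at layer $j$ with $p_3\ge0.9$ crosses it. During the crossing, $\mathbf p$ changes by $O(\kappa_j)$. Moreover,
$$\alpha_{j-1}^{\rm out}=\alpha_{j-1}^{\rm in}+M_j\,c\,\cos(\alpha_j^{\rm in}+\varphi_j)+O(\lambda_j^{-\delta}),\qquad M_j=\frac{\lambda_j^\delta}{2j(j-1)}.$$
Here $c=(1+m^2)/p_3^2\ge1$ depends only on the incoming line. The constants are uniform in $j$, in the line and in $\varphi_j$.

*Proof.* Drop the index $j$ from $\lambda,d,\kappa,a$. Write the incoming line as $x^0+\tau\mathbf p$ with $x^0_3=z_j$. Its slope $m=p_1/p_3$ satisfies $|m|\le1/2$. Put
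$$A(\tau,y)=\int_{-3d}^\tau\nabla U_j(x^0+\tau'\mathbf p+y)\,d\tau'.$$
The phase of this integral has second derivative of size $\lambda/d$. The amplitudes of $\nabla^iU_j$ have supremum and total variation at most $Ca\lambda^i$. Van der Corput's lemma therefore gives $|A|\le C\kappa$ and $|\nabla_yA|\le C\kappa\lambda$, uniformly in $\tau$ and $y$.

Write the trajectory in the potential $U_j$ as $x^0+\tau\mathbf p+y(\tau)$, with $y=y'=0$ at $\tau=-3d$. Then
$$y'(\tau)=A(\tau,y(\tau))-\int_{-3d}^\tau\nabla_yA(\tau',y(\tau'))\,y'(\tau')\,d\tau'.$$
Since $\kappa\lambda d=\lambda^{\delta-\theta}$ is small, we get $|y'|\le C\kappa$ and $|y|\le C\kappa d$ for $|\tau|\le3d$. So the trajectory meets no other layer during this time, it has crossed layer $j$ by $\tau=3d$, and
$$y'(3d)=A(3d,0)+O(\kappa\lambda^{\delta-\theta}).$$

Completing the square, the first component of $A(3d,0)$ is
$$\frac{a\lambda}{p_3}\int\chi(u/d)\cos\Big(\alpha_j^{\rm in}+\varphi_j+\frac\pi4-\frac{\lambda(u-md)^2}{2d}\Big)du .$$
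On the support of $1-\chi(u/d)$ we have $|u-md|\ge d/2$. One integration by parts shows that replacing $\chi$ by $1$ changes the integral by $O(1/\lambda)$. The Fresnel formula $\int e^{-i\lambda u^2/2d}du=(2\pi d/\lambda)^{1/2}e^{-i\pi/4}$ then gives
$$\Delta p_1=\frac\kappa{p_3}\cos(\alpha_j^{\rm in}+\varphi_j)+O\big(\kappa\lambda^{\delta-\theta}+\kappa\lambda^{-(1-\theta)/2}\big).$$
By the choice of $\delta$, the error is $O(\kappa\lambda^{-2\delta})$.

Outside the layer $m=p_1(1-p_1^2-p_2^2)^{-1/2}$, so $\partial m/\partial p_1=(1+m^2)/p_3$. Hence
$$\Delta m=\kappa c\cos(\alpha_j^{\rm in}+\varphi_j)+O(\kappa\lambda^{-2\delta}).$$
The intercept of the line at height $z_j$ changes by $O(\kappa d)$, and so does $m^2d_{j-1}/2$. Therefore
$$\Delta\alpha_{j-1}=\tfrac\lambda2\big[(z_{j-1}-z_j)\Delta m+O(\kappa d)\big],$$
which is the claim. ∎

### 6.3 The smooth flows do not converge

We use an elementary bound. If $\varphi$ is uniform on $[0,2\pi]$, $M\ge1$, $\beta\in\mathbb R$ and $0<\epsilon\le1$, then
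$$\mathbb P\big(\operatorname{dist}(\beta+M\cos\varphi,\,2\pi\mathbb Z)\le\epsilon\big)\le C\sqrt\epsilon. \tag{20}$$
Indeed, $M\cos\varphi$ has density $\pi^{-1}(M^2-t^2)^{-1/2}$, which increases with $|t|$. Each interval of length $2\epsilon$ has probability at most $C\sqrt\epsilon$. All but a bounded number of the target intervals have probability at most $C\epsilon$ times that of the adjacent gap farther from $0$. Summing gives (20).

Fix a compact set $E\subset\{-2\le x_3\le-1,\ \hat k_3\ge0.95\}$ of positive measure, and let $T=4$. Since $\sum_{j\ge j_0}\kappa_j$ is small, all rays from $E$ keep $p_3\ge0.9$ and pass all layers before time $T$.

Fix $z\in E$ and $l>j_0$, and compare the rays from $z$ for $\nu_l$ and $\nu_{l-1}$. They meet the layers in order of decreasing index. Call them *separated at level $j$* if the phases of their lines after layer $j+1$ satisfy
$$\operatorname{dist}(\alpha_j-\alpha_j',\,2\pi\mathbb Z)\ge j^{-4}.$$
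These lines depend only on the $\varphi_i$ with $i>j$.

Condition on those phases. By Lemma 8, after layer $j$,
$$\alpha_{j-1}-\alpha'_{j-1}=\beta+M\cos(\varphi_j+\beta')+O(\lambda_j^{-\delta}),\qquad M=M_j\big|ce^{i\alpha_j}-c'e^{i\alpha_j'}\big|,$$
where $\beta,\beta',M$ are fixed by the conditioning.

For $j=l$, the second ray is not deflected, so $c'=0$ and $M\ge M_l\ge1$. For $j<l$ we have $c,c'\ge1$, and separation at level $j$ gives
$$M\ge2M_j\big|\sin\tfrac12(\alpha_j-\alpha_j')\big|\ge\tfrac12M_jj^{-4}\ge1.$$
In both cases, (20) shows that separation at level $j-1$ fails with conditional probability at most $Cj^{-2}$. For large $j_0$, the two rays are therefore separated at level $j_0-1$ with probability at least $1/2$.

The final phase $\alpha_{j_0-1}$ is a continuous function of the state at time $T$, and this state lies in a fixed compact subset of $\{k_3>0\}$. Let $g\in C_c(\mathbb D)$ agree with that function there. Integrating over $z\in E$ gives
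$$\mathbb E\,\|g\circ\Phi^l_T-g\circ\Phi_T^{l-1}\|_2^2\ge\tfrac12|E|\,j_0^{-8}\qquad\text{for all }l>j_0.$$
These norms are bounded by $2\|g\|_2$. By dominated convergence, there is a choice of phases for which
$$g\circ\Phi_T^l\ \text{ does not converge in }L^2. \tag{21}$$
Fix such a choice.

### 6.4 Non-uniqueness

Consider bounded weak solutions of $\partial_tu+Bu=0$ with compact support in $[0,T]\times\mathbb D$, taken weakly continuous in time. Suppose that they are determined by their initial values. By the symmetry $u\mapsto u(T-t,x,-k)$, they are then also determined by their final values.

The functions $u^l(t)=g\circ\Phi^l_{T-t}$ solve the equation for $\nu_l$. They are uniformly bounded, have a common compact support by (15), and are weakly equicontinuous in time. Since $b_l\to b$ in $L^1_{\rm loc}$, every limit point is a solution with final value $g$. So $u^l(t)$ converges weakly, for each $t$, to the unique such solution $u(t)$. In particular $\|u(0)\|_2\le\|g\|_2$.

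In the same way, $u(0)\circ\Phi^l_{-t}$ converges weakly to the solution with initial value $u(0)$, which is $u$. At $t=T$ this gives $\|g\|_2\le\|u(0)\|_2$. Hence $\|u(0)\|_2=\|g\|_2=\|u^l(0)\|_2$, so $u^l(0)\to u(0)$ strongly. This contradicts (21).

There is therefore a nonzero, bounded, compactly supported solution $u$ with $u(0)=0$. For a large compact set $V\subset\mathbb D$, let $\tilde u\ge0$ be a weak limit point of $\|u\|_\infty\mathbf 1_V\circ\Phi^l_{-t}$. It is a solution, and by (15) it equals $\|u\|_\infty$ on the support of $u$. Then $\tilde uI_2$ and $(\tilde u+u)I_2$ are the two required solutions. ∎

**Remark.** In the variables $(x_1,x_3)$, system (19) is Newton's equation in the plane, and the admissible initial data $(x_1,x_3,p_1,p_3)$ contain an open set. The same proof therefore gives, for each $\alpha<1/2$, a bounded gradient force in $C^{0,\alpha}(\mathbb R^2)$ whose Liouville equation has non-unique bounded solutions. So the exponent $1/2$ in Corollary 4 is also sharp.
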